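\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ax}{Ax}

\begin{document}


\title{Nielsen equivalence in direct products of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a free group of rank $n\ge 2$. The bases of the two factors together form a generating $2n$-tuple of $F\times F$. Grigorchuk and Kurchanov conjectured that every generating $2n$-tuple arises from this one by Nielsen moves and an automorphism of $F\times F$, a statement that would imply the Andrews--Curtis conjecture. We prove that their conjecture is false for every $n\ge 2$. We write down an explicit sequence of generating $2n$-tuples that represents infinitely many equivalence classes. No tuple equivalent to one of these has an entry in each of the two factors.
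\end{abstract}

\subjclass[2020]{Primary 20F05, Secondary 20E05, 20F65, 57M07}
\keywords{Nielsen equivalence, Grigorchuk--Kurchanov conjecture, Stallings folds}

\maketitle

\section{Introduction}

Let $G$ be a group and let $(g_1,\dots,g_k)\in G^k$. A \emph{Nielsen move} on this tuple is one of the following operations:
\begin{enumerate}
\item permuting the entries;
\item replacing some $g_i$ by $g_i^{-1}$;
\item replacing some $g_i$ by $g_ig_j$, where $j\ne i$.
\end{enumerate}
Tuples joined by a finite sequence of such moves are \emph{Nielsen equivalent}. Nielsen proved that these moves generate the automorphism group of the free group $F_k$. Hence, if a tuple is the image of a basis of $F_k$ under a homomorphism $F_k\to G$, then its Nielsen class consists of the images of all bases of $F_k$. We call two generating $k$-tuples \emph{equivalent} if some automorphism of $G$ takes one of them into the Nielsen class of the other. Equivalence classes are thus the orbits of $\Aut(F_k)\times\Aut(G)$ on the set of epimorphisms $F_k\to G$.

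Throughout the paper $F=F(x_1,\dots,x_n)$ is a free group of rank $n\ge2$. By another theorem of Nielsen, every generating tuple of $F$ can be moved to $(x_1,\dots,x_n,1,\dots,1)$. We are concerned with the corresponding question for $F\times F$. This group has rank $2n$, and we call
\[
\mathcal S=\big((x_1,1),\dots,(x_n,1),(1,x_1),\dots,(1,x_n)\big)
\]
its \emph{standard} generating tuple.

Interest in epimorphisms onto $F\times F$ comes from topology. A Heegaard splitting of genus $n$ of a homotopy $3$-sphere gives an epimorphism from the fundamental group of the Heegaard surface onto $F\times F$. By work of Stallings \cite{S1}, Jaco \cite{J} and Waldhausen \cite{W}, the Poincar\'e conjecture, now a theorem of Perelman, amounts to the uniqueness of such epimorphisms up to automorphisms of the source and the target. Grigorchuk and Kurchanov \cite{GK} proposed the same statement with a free group in place of the surface group.

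\begin{conj}[Grigorchuk--Kurchanov]\label{GK}
Every generating $2n$-tuple of $F\times F$ is equivalent to $\mathcal S$.
\end{conj}

This is a strengthening of the Andrews--Curtis conjecture \cite{AC}. If $r_1,\dots,r_n$ normally generate $F$, then the elements $(x_i,x_i)$ and $(1,r_i)$ generate $F\times F$, and if this tuple is equivalent to $\mathcal S$, then $(r_1,\dots,r_n)$ can be trivialized by Andrews--Curtis moves; see \cite{GK}.

\medskip
We recall some of what is known about Nielsen classes in other infinite groups; a recent account is in \cite{K}. Invariants from Fox calculus and $K$-theory distinguish generating tuples of Fuchsian groups, by Lustig and Moriah \cite{LM}, and of metabelian groups, by Evans \cite{E}.

\smallskip
Cancellation methods give uniqueness theorems for surface groups, due to Zieschang \cite{Z} and Louder \cite{L}, and for generic groups, due to Kapovich and Schupp \cite{KS}. Kapovich and Weidmann \cite{KW1,KW2} used Stallings folds to exhibit generating tuples of small cancellation groups that stay inequivalent after trivial entries are added. To our knowledge, Conjecture~\ref{GK} had not been decided for any $n\ge2$.

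\medskip
Our main result is that the conjecture fails in every rank.

\begin{thm}\label{main}
Let $F$ be a free group of rank $n\ge 2$. Then $F\times F$ has infinitely many equivalence classes of generating $2n$-tuples.
\end{thm}

The examples are explicit. Fix a reduced word $e$ in $F$ that begins and ends with $x_2$ and in which every reduced word of length two occurs at least four times. Put
\[
e_j=e(x_1^j,\dots,x_n^j),\qquad w=e_2^{-1}x_1e_2x_1^{-1},
\]
and for $m\ge0$ put
\[
\mathcal T_m=\big((x_1w^{-m},x_1),\dots,(x_nw^{-m},x_n),\ (w^mx_1,x_1^2),\dots,(w^mx_n,x_n^2)\big).\tag{$\dag$}
\]
Each $\mathcal T_m$ generates $F\times F$. We show in Theorem~\ref{thm:main} that for $m\ge 86$ no tuple equivalent to $\mathcal T_m$ has both an entry in $F\times 1$ and an entry in $1\times F$. This is an analogue of strong irreducibility for Heegaard splittings \cite{CG}, a property that no splitting of the $3$-sphere of genus at least two has.

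\medskip
The proof rests on the idea of Kapovich and Weidmann in \cite{KW1}. They fold a graph representing a tuple, stop just before a copy of the rose appears, and observe that some word cannot be read at that moment. Small cancellation theory and genericity force this word to be readable, which is a contradiction. We stop the folding just before a certain graph $\Gamma$ of rank $2n-1$ appears, whose fundamental group embeds in both factors of $F\times F$. The part of the random relators is played by the long power $w^m$, and that of small cancellation theory by Lemma~\ref{survive}, which is in the spirit of Baumslag's lemma on big powers \cite{B}.

\smallskip
The tuples $\mathcal T_m$ generate because inserting $w^m$ into a conjugator of $w$ has no effect on the conjugate. A similar device yields the normal generators of knot groups found by Silver, Whitten and Williams \cite{SWW}.

\smallskip
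Theorem~\ref{main} does not disprove the Andrews--Curtis conjecture. The tuple $\mathcal T_m$ corresponds to the balanced presentation
\[
\langle x_1,\dots,x_n\mid w^mx_i=(x_iw^{-m})^2\text{ for }1\le i\le n\rangle
\]
of the trivial group, and we do not decide whether this presentation is Andrews--Curtis trivial.

\section{Segments in the Cayley tree}

We identify elements of $F$ with reduced words. An element $y$ \emph{contains} a word $u$ if $u$ is a subword of $y$. It \emph{cyclically contains} $u$ if some cyclically reduced conjugate of $y$ contains $u$. To contain $u^{\pm k}$ means to contain $u^k$ or $u^{-k}$.

Let $X$ be the Cayley tree of $F$, on which $F$ acts from the left. The segment $[y,y']$ of $X$ is labeled by $y^{-1}y'$. The axis of an element $z\neq1$ is denoted by $\Ax(z)$.

\begin{lem}\label{overlap}
Let $y,z\in F$ with $z\ne1$. Then every edge of $[1,y]\cap z[1,y]$ lies in $[1,z]\cup\Ax(z)$.
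\end{lem}

\begin{proof}
Let $\pi$ be the nearest point projection of $X$ onto $\Ax(z)$. We have
\[
[1,y]\subseteq[1,\pi(1)]\cup\Ax(z)\cup[\pi(y),y],
\]
and both $[1,\pi(1)]$ and $z[1,\pi(1)]$ are contained in $[1,z]$. An edge violating the lemma would therefore lie in $[\pi(y),y]$ and in $z[\pi(y),y]$. These segments are disjoint, as they project to the distinct points $\pi(y)$ and $z\pi(y)$.
\end{proof}

\begin{defn}[Blocks and connectors]
Let $y=\ell_1z_1\cdots\ell_rz_r$ in $F$, with cancellation allowed between the factors. Extend the indices periodically to $\mathbb Z$. Spelling out the factors one after another gives a $y$-invariant bi-infinite path in $X$. Its segments labeled by the $\ell_i$ are the \emph{blocks} of the factorization, and those labeled by the $z_i$ are the \emph{connectors}.

The \emph{head} of a block is its intersection with the union of the preceding connector and the preceding block. The \emph{tail} is its intersection with the union of the following connector and the following block.
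\end{defn}

Since $X$ is a tree, the head is an initial segment of the block and the tail is a terminal segment. The remaining edges, if there are any, form a segment, which we call the \emph{middle} of the block.

\begin{lem}\label{middle}
If every block has a nonempty middle, then $y\ne1$ and $y$ cyclically contains the label of each middle.
\end{lem}

\begin{proof}
Let $J_i$ be the middle of the $i$-th block, oriented along the block. The part of the path between the end of $J_i$ and the start of $J_{i+1}$ crosses no edge of $J_i\cup J_{i+1}$. The same is then true of the geodesic $K_i$ joining these two points. Moreover $J_i$ and $J_{i+1}$ have no edge in common. Hence the path $\cdots J_iK_iJ_{i+1}K_{i+1}\cdots$ does not backtrack. As $J_{i+r}=yJ_i$, the label of $J_iK_i\cdots J_{i+r-1}K_{i+r-1}$ is a cyclically reduced conjugate of $y$.
\end{proof}

\section{The generating tuples}

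Paths in graphs are edge-paths. A \emph{labeling} $\lambda$ of a graph assigns an element of $F$ to each oriented edge $f$, with $\lambda(f^{-1})=\lambda(f)^{-1}$. It extends multiplicatively to paths. A \emph{turn} is an unordered pair of distinct oriented edges with the same initial vertex. A reduced path \emph{takes} the turn $\{f^{-1},f'\}$ at each of its subpaths $ff'$. For a cyclically reduced loop considered up to cyclic permutation, we also count the turn between the last edge and the first.

\begin{conv}
Let $\Gamma$ be the graph with two vertices $o,o'$, with edges $a_1,\dots,a_n$ from $o$ to $o'$, and with edges $b_1,\dots,b_n$ from $o'$ to $o$. Let $\Delta$ be obtained from $\Gamma$ by adding an edge $\tau$ from $o$ to $o'$. Given $m\ge0$, define labelings $\alpha$ and $\beta$ of $\Delta$ by
\[
\begin{aligned}
\alpha(a_i)&=x_i,&\qquad\alpha(b_i)&=x_i,&\qquad\alpha(\tau)&=w^m,\\
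\beta(a_i)&=x_i,&\beta(b_i)&=x_i^2,&\beta(\tau)&=1.
\end{aligned}
\]
The loops $a_i\tau^{-1}$ and $\tau b_i$ form a basis of $\pi_1(\Delta,o)$, and the homomorphism
\[
(\alpha,\beta):\pi_1(\Delta,o)\to F\times F
\]
takes this basis to the tuple $\mathcal T_m$ of $(\dag)$.
\end{conv}

For either labeling, at each vertex of $\Gamma$ and for each letter $x_i^{\pm1}$ there is exactly one outgoing oriented edge of $\Gamma$ whose label begins with this letter. In particular the label of a reduced path in $\Gamma$ is reduced as written.

Let $c$ and $c'$ be the paths in $\Gamma$ with $\alpha$-label $w$ that start at $o$ and at $o'$ respectively. The path with $\alpha$-label $e_2$ starting at either vertex is a loop, and its $\beta$-label is $e_3$. Hence $c$ and $c'$ are loops, with $\beta$-labels
\[
v=\beta(c)=e_3^{-1}x_1e_3x_1^{-1},\qquad v'=\beta(c')=e_3^{-1}x_1^2e_3x_1^{-2}.
\]
Since $e$ begins and ends with $x_2$, the words $w,v,v'$ are cyclically reduced as written.

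\begin{prop}\label{generates}
For every $m\ge0$ the tuple $\mathcal T_m$ generates $F\times F$.
\end{prop}

\begin{proof}
Let $H$ be the subgroup generated by $\mathcal T_m$. The loops $c$ and $\tau c'\tau^{-1}$ show that $H$ contains $(w,v)$ and $(w^mww^{-m},v')=(w,v')$. We compute
\[
v^{-1}v'=x_1e_3^{-1}x_1e_3x_1^{-2}=x_1vx_1^{-1},
\]
so that $(1,x_1vx_1^{-1})\in H$. Conjugating by the first entry of $\mathcal T_m$ gives $(1,v)\in H$, and hence $(w,1)\in H$. Therefore $H$ contains all $(x_i,x_i)$ and all $(x_i,x_i^2)$, and these generate $F\times F$.
\end{proof}

We record two properties of $c$ and $c'$. First, each of them takes every turn of $\Gamma$ at least four times, not counting the turn between the last edge and the first. Indeed, by the choice of $e$, the loop with $\alpha$-label $e_2$ at a vertex takes every turn at this vertex at least four times, and each of $c,c'$ runs through both of these loops. Second, neither of them is a proper power. Indeed, among the maximal powers of generators in the cyclic word $w$ exactly one has exponent $1$, so $w$ is not a proper power.

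\begin{defn}[Test pairs]
A \emph{test pair} $(\lambda,u)$ is one of the three pairs $(\alpha,w)$, $(\beta,v)$ and $(\beta,v')$.
\end{defn}

\begin{lem}\label{rigid}
Let $(\lambda,u)$ be a test pair, let $s$ be a reduced path in $\Gamma$ and let $j\ne0$. Then each occurrence of $u^j$ in $\lambda(s)$ is the label of a subpath $d^j$ of $s$, where $d\in\{c,c'\}$. If $u=v$ then $d=c$, and if $u=v'$ then $d=c'$.
\end{lem}

\begin{proof}
We may assume $j>0$. For $\lambda=\alpha$ every edge of $\Gamma$ carries one letter and a path is determined by its initial vertex and its label, so the claim is clear.

Let $\lambda=\beta$. Every edge is labeled by a power of a single generator. The factor $x_1$ or $x_1^2$ in the middle of the first copy of $u$ stands between the letters $x_2^{-1}$ and $x_2$, so it is the label of a subpath of $s$. This subpath must be $a_1$ if $u=v$ and $b_1$ if $u=v'$. Moving outwards from it in both directions, each further edge of $s$ is determined by the next letter. Thus $s$ follows $c^j$, respectively $c'^j$, along the whole occurrence.
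\end{proof}

\begin{lem}\label{poor}
Let $(\lambda,u)$ be a test pair and let $s$ be a reduced path in $\Gamma$ that takes some turn $\kappa$ of $\Gamma$ at most twice. Then the following hold:
\begin{enumerate}
\item The word $\lambda(s)$ does not contain $u^{\pm1}$.
\item If $s$ is a nontrivial loop, then $\lambda(s)\ne1$ and no segment of $\Ax(\lambda(s))$ is labeled by $u^{\pm2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma~\ref{rigid}, since $c$ and $c'$ take $\kappa$ at least four times.

For (2), let $s_0$ be the cyclically reduced part of $s$. As a cyclic loop it takes $\kappa$ at most three times. We have $\lambda(s)\ne 1$, and $\Ax(\lambda(s))$ carries the label of the periodic path $\cdots s_0s_0s_0\cdots$. If this label contains $u^{\pm2}$, then the periodic path contains $d^{\pm2}$ with $d\in\{c,c'\}$.

If $|d|\le|s_0|$, then the turns taken by one copy of $d^{\pm1}$ occupy distinct positions modulo $|s_0|$. So the cyclic loop $s_0$ takes $\kappa$ at least four times, a contradiction. If $|d|>|s_0|$, we use the theorem of Fine and Wilf \cite{FW}: a word with periods $i$ and $j$ and of length at least $i+j$ has period $\gcd(i,j)$. The path $d^{2}$ has periods $|d|$ and $|s_0|$, so $d$ is a proper power. This is again a contradiction.
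\end{proof}

\section{Stallings folds and bases}

All graphs in this section are finite. A \emph{fold} identifies two distinct edges that have the same initial vertex. We use the following facts from \cite{S2}. Every morphism of graphs is a sequence of folds followed by an immersion. A fold is surjective on fundamental groups, and it is injective on them only if the two edges have distinct terminal vertices. Finally, let $\Omega$ be a connected graph without vertices of degree one. Then an immersion of a connected graph into $\Omega$ that is surjective on fundamental groups is an isomorphism. It follows that a morphism to $\Omega$ which is a homotopy equivalence is a composition of folds of edges with distinct terminal vertices.

The next lemma is the argument of \cite[Section~4]{KW1}, with an arbitrary subgraph in place of the rose; compare also \cite{HW}. If a graph $\Theta$ maps to $\Omega$ and $\Lambda\subseteq\Omega$, then a \emph{copy} of $\Lambda$ in $\Theta$ is a subgraph that maps isomorphically onto $\Lambda$.

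\begin{lem}\label{lastfold}
Let $\Omega$ be a connected graph without vertices of degree one and let $\Lambda$ be a subgraph. Let $\Theta\to\Omega$ be a morphism that is a homotopy equivalence, and suppose that $\Theta$ contains no copy of $\Lambda$. Then this morphism factors as $\Theta\to\Theta'\to\Omega$ so that the following hold:
\begin{enumerate}
\item Both morphisms are homotopy equivalences, and $\Theta'$ contains a copy $\Lambda'$ of $\Lambda$.
\item There is a turn $\kappa$ of $\Lambda'$ such that, whenever a path of $\Theta$ has reduced image in $\Omega$, its image in $\Theta'$ does not take $\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Write the morphism as a sequence of folds $\Theta=\Theta_0\to\dots\to\Theta_r=\Omega$. Let $\Theta'=\Theta_j$ be the first of these graphs that contains a copy $\Lambda'$ of $\Lambda$. Then $j\ge1$, and it suffices to find a turn of $\Lambda'$ that is not the image of a turn of $\Theta_{j-1}$.

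Suppose that every turn of $\Lambda'$ lifts. The fold $\Theta_{j-1}\to\Theta_j$ identifies edges $f_1,f_2$ to an edge $f$, and their terminal vertices $y_1\ne y_2$ to a vertex $y$. All other vertices and edges of $\Theta_j$ have a unique preimage. For each oriented edge other than $f^{-1}$, all of its lifts start at one vertex; this includes $f$, because $f_1$ and $f_2$ have a common initial vertex.

Consider the oriented edges of $\Lambda'$ that start at $y$ and differ from $f^{-1}$. Since the turns between them lift, their lifts all start at the same vertex, say $y_1$. Now send $y$ to $y_1$ and $f$ to $f_1$, as far as these belong to $\Lambda'$, and send everything else in $\Lambda'$ to its unique preimage. This respects initial vertices, and so gives a copy of $\Lambda$ in $\Theta_{j-1}$. That contradicts the choice of $j$.
\end{proof}

\begin{defn}[Slides]
Let $g$ and $g'$ be reduced paths in $\Gamma$, possibly trivial, that start at $o$ and at $o'$ respectively. Let $\Delta'$ be obtained from $\Gamma$ by adding an edge $\tau'$ from the end of $g$ to the end of $g'$. We call $\Delta'$ a \emph{slide} of $\Delta$. It comes with the homotopy equivalence $\Delta'\to\Delta$ that is the identity on $\Gamma$ and sends $\tau'$ to $g^{-1}\tau g'$. We label $\Delta'$ accordingly:
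\[
\alpha(\tau')=\alpha(g)^{-1}w^m\alpha(g'),\qquad\beta(\tau')=\beta(g)^{-1}\beta(g').
\]
\end{defn}

Every nontrivial element of $\pi_1(\Delta,o)$ is thus represented, up to conjugacy, by a cyclically reduced loop in $\Delta'$. The two labels of this loop are conjugate to the images of the element under $\alpha$ and $\beta$.

\begin{prop}\label{slide}
For every basis of $\pi_1(\Delta,o)$ there are a slide $\Delta'$ and a turn $\kappa$ of $\Gamma$ such that none of the cyclically reduced loops in $\Delta'$ representing the basis elements takes $\kappa$.
\end{prop}

\begin{proof}
Write each basis element as a reduced loop $hph^{-1}$ with $p$ cyclically reduced. Represent it by a \emph{lollipop}, that is, a segment spelling $h$ with a circle spelling $p$ attached at its end. Let $\Theta$ be the wedge of these lollipops. Then $\Theta\to\Delta$ is a homotopy equivalence. Distinct embedded circles of $\Theta$ have no common edge, so $\Theta$ contains no copy of $\Gamma$.

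Apply Lemma~\ref{lastfold} with $\Omega=\Delta$ and $\Lambda=\Gamma$, and identify $\Lambda'$ with $\Gamma$. The circles of $\Theta$ map to cyclically reduced loops in $\Theta'$. These do not take $\kappa$, as one sees by applying part (2) of the lemma to paths that run twice around a circle. They lie in the graph obtained from $\Theta'$ by repeatedly deleting vertices of degree one. This graph contains $\Gamma$ and its rank exceeds that of $\Gamma$ by one. It therefore consists of $\Gamma$ and either an arc attached at both ends or a lollipop attached at its free end.

Replace the arc or lollipop by a single edge $\tau'$, mapped along the arc or once around the lollipop. This does not change the nontrivial maximal subpaths in $\Gamma$ of any cyclically reduced loop. We obtain a homotopy equivalence $\Gamma\cup\tau'\to\Delta$ that is the identity on $\Gamma$, and the loops in $\Gamma\cup\tau'$ representing the basis do not take $\kappa$.

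It remains to see that this is a slide. The reduced image of $\tau'$ crosses $\tau$, so it has the form $g^{-1}\zeta g'$, where $g,g'$ lie in $\Gamma$ and $\zeta$ begins and ends with $\tau^{\pm1}$. Attach to $\Gamma$ an arc spelling $\zeta$. The resulting graph also maps to $\Delta$ by a homotopy equivalence. If $\zeta$ and $\zeta^{-1}$ begin with different edges, this map is an immersion. It is then an isomorphism, and $\zeta=\tau^{\pm1}$. Otherwise $\zeta$ is a loop, and folding its two ends together as far as possible turns the arc into a lollipop and the map into an immersion. This immersion would be an isomorphism although its source has more than two vertices, which is absurd. So $\zeta=\tau$, after reversing $\tau'$ if necessary.
\end{proof}

The following consequence of Lemma~\ref{lastfold} will take care of automorphisms of $F$. A similar count appears in \cite{BST}.

\begin{cor}\label{length}
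Suppose that $y\in F$ cyclically contains $v^{\pm k}$ or $v'^{\pm k}$. Then every automorphic image of $y$ has length at least $k$.
\end{cor}

\begin{proof}
Let $y=\varphi(z)$ with $\varphi\in\Aut(F)$. Let $R$ be the rose with edges $x_1,\dots,x_n$. We claim that there are $h\in F$ and a turn $\kappa$ of $R$ such that none of the words $y_i=h^{-1}\varphi(x_i)h$ takes $\kappa$. This is clear if all $\varphi(x_i)$ are letters. Otherwise apply Lemma~\ref{lastfold} with $\Omega=\Lambda=R$ to the wedge of $n$ circles spelling the $\varphi(x_i)$. The graph $\Theta'$ is a copy of $R$ with trees attached, and we take for $h$ the label of the shortest path from the base vertex to this copy.

The cyclic reduction of $y$ is a cyclic concatenation of at most $|z|$ subwords of the $y_i^{\pm1}$. Hence it takes $\kappa$ at most $|z|$ times. On the other hand it takes $\kappa$ at least $k$ times, since $v$ and $v'$ contain every reduced word of length two.
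\end{proof}

\section{Consequences of a missing turn}

A slide can remove the power $w^m$ from the $\alpha$-label of $\tau$, but only by creating a long power in the $\beta$-label.

\begin{lem}\label{dichotomy}
Let $N\ge1$ and $m\ge 3N+2$. For every slide $\Delta'$ there is a test pair $(\lambda,u)$ such that $\lambda(\tau')$ contains $u^{\pm N}$.
\end{lem}

\begin{proof}
Write the paths defining the slide as reduced concatenations $g=c^jg_1$ and $g'=c'^{j'}g_1'$, with $|j|$ and $|j'|$ maximal. Then neither $\alpha(g_1)$ nor $\alpha(g_1')$ begins with $w^{\pm1}$, and
\[
\alpha(\tau')=\alpha(g_1)^{-1}\,w^{m-j+j'}\,\alpha(g_1').
\]
If $|j|,|j'|\le N$, then the exponent is at least $N+2$, and fewer than $|w|$ letters of the power cancel on each side. So $\alpha(\tau')$ contains $w^N$.

Suppose that $|j|>N$. Then $\beta(g)$ begins with $v^{\pm(N+1)}$. By Lemma~\ref{rigid} the word $\beta(g')$ does not begin with $v^{\pm1}$, because $g'$ starts at $o'$ and $c$ is based at $o$. So fewer than $|v|$ letters of $\beta(g)$ cancel in $\beta(\tau')=\beta(g)^{-1}\beta(g')$, and $\beta(\tau')$ contains $v^{\pm N}$. In the same way $\beta(\tau')$ contains $v'^{\pm N}$ if $|j'|>N$.
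\end{proof}

We now show that a loop which misses a turn of $\Gamma$ cannot cancel such a power.

\begin{lem}\label{survive}
Let $k\ge1$ and $N=3k+25$. Let $\Delta'$ be a slide and let $(\lambda,u)$ be a test pair such that $\lambda(\tau')$ contains $u^{\pm N}$. Let $p$ be a nontrivial cyclically reduced loop in $\Delta'$ that does not take some turn $\kappa$ of $\Gamma$. Then the following hold:
\begin{enumerate}
\item We have $\lambda(p)\ne1$.
\item If $p$ crosses $\tau'$ and is not a power of a loop that crosses $\tau'$ exactly once, then $\lambda(p)$ cyclically contains $u^{\pm k}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\ell=\lambda(\tau')$. If $p$ lies in $\Gamma$, then $\lambda(p)\ne1$. If $p$ is, up to cyclic permutation, a power of a loop $\tau's$ with $s$ in $\Gamma$, then $\ell\lambda(s)\ne1$ by Lemma~\ref{poor}(1), and again $\lambda(p)\ne1$. So it suffices to prove (2). Write
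\[
p=\tau'^{\varepsilon_1}s_1\cdots\tau'^{\varepsilon_r}s_r,\qquad\varepsilon_i=\pm1,\tag{$\ast$}
\]
with indices modulo $r$. The $s_i$ are reduced paths in $\Gamma$ that do not take $\kappa$, and $s_i$ is a nontrivial loop whenever $\varepsilon_i\ne\varepsilon_{i+1}$.

A \emph{$u$-segment} is a segment of $X$ labeled by a subword of some power $u^j$, $j\in\mathbb Z$. Its \emph{size} is its length divided by $|u|$. The label of a $u$-segment of size at least $j+1$ contains $u^{\pm j}$. Lemma~\ref{poor} therefore gives the following.

\begin{itemize}
\item[($\ast\ast$)] Let $s$ be a reduced path in $\Gamma$ that takes $\kappa$ at most twice. Then a $u$-segment meets each translate of $[1,\lambda(s)]$ in size less than $2$. If $s$ is a nontrivial loop, then a $u$-segment meets each translate of $\Ax(\lambda(s))$ in size less than $3$.
\end{itemize}

Consider the factorization of $\lambda(p)$ given by $(\ast)$, with blocks labeled by the $\ell^{\varepsilon_i}$ and connectors labeled by the $\lambda(s_i)$. We distinguish two cases.

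\medskip\noindent{\bf Case 1:} Whenever $\varepsilon_i=\varepsilon_{i+1}$, the intersection of the $i$-th and the $(i+1)$-st block contains no $u$-segment of size at least $k+10$.

Take a block, and translate it to $[1,\ell^{\varepsilon_{i+1}}]$. It contains a $u$-segment $S$ of size $N$. The preceding connector is $[1,z]$, where $z=\lambda(s_i)^{-1}$, and the preceding block is $z[1,\ell^{-\varepsilon_i}]$.

If $\varepsilon_i=\varepsilon_{i+1}$, then by $(\ast\ast)$ and the assumption of this case the head meets $S$ in size less than $2+(k+10)$. If $\varepsilon_i\ne\varepsilon_{i+1}$, then by Lemma~\ref{overlap} every edge of the head lies in $[1,z]\cup\Ax(z)$, so the head meets $S$ in size less than $5$. The same bounds hold for the tail, as we see by inverting $p$.

Hence the middle of every block contains a $u$-segment of size greater than $N-2(k+12)=k+1$. The claim follows from Lemma~\ref{middle}.

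\medskip\noindent{\bf Case 2:} For some $i$ with $\varepsilon_i=\varepsilon_{i+1}$, the $i$-th and the $(i+1)$-st block share a $u$-segment $S$ of size at least $k+10$.

After inverting $p$ if necessary, we have $\varepsilon_i=\varepsilon_{i+1}=1$. Put $s=s_i$ and consider the loop $t=\tau's$. As above, $y=\lambda(t)=\ell\lambda(s)$ is nontrivial. Write it as a reduced product $y=hy_0h^{-1}$ with $y_0$ cyclically reduced.

Up to translation the two blocks are $[1,\ell]$ and $y[1,\ell]$, and $[1,\ell]\subseteq[1,y]\cup[\ell,y]$. So $S$ is covered by two translates of $[1,\lambda(s)]$ together with
\[
[1,y]\cap[y,y^2]=y[1,h].
\]
By $(\ast\ast)$, the segment $[1,h]$ contains a $u$-segment $S_0$ of size greater than $k+6$.

We now change the factorization. Substituting $\tau'=ts^{-1}$ in $(\ast)$ shows that $p$ is freely homotopic to $t^{\varepsilon_1}s_1'\cdots t^{\varepsilon_r}s_r'$. Here the loop $s_j'$ is the reduced form of
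\[
s^{-1}s_j,\qquad s^{-1}s_js,\qquad s_j\qquad\text{or}\qquad s_js,
\]
according as $(\varepsilon_j,\varepsilon_{j+1})$ is $(1,1)$, $(1,-1)$, $(-1,1)$ or $(-1,-1)$. Each $s_j'$ is a concatenation of at most three paths that do not take $\kappa$, so it takes $\kappa$ at most twice. It is nontrivial if $\varepsilon_j\ne\varepsilon_{j+1}$. The $s_j'$ are not all trivial, since otherwise $p=(\tau's)^r$. Deleting the trivial ones and permuting cyclically, we find that $\lambda(p)$ is conjugate to a product
\[
y^{n_1}z_1\cdots y^{n_q}z_q,
\]
where $q\ge1$, all $n_j\ne0$, and each $z_j$ is the label of a nontrivial reduced loop in $\Gamma$ that takes $\kappa$ at most twice.

Take a block of this new factorization, and translate it to $[1,y^{n_{j+1}}]$. Its label is the reduced word $hy_0^{n_{j+1}}h^{-1}$. With $z=z_j^{-1}$, the preceding connector is $[1,z]$ and the preceding block is $z[1,y^{-n_j}]$. Since $[1,h]\subseteq[1,y^{-n_j}]$, Lemma~\ref{overlap} shows that every edge of $[1,h]$ belonging to the head lies in $[1,z]\cup\Ax(z)$. So the head meets $S_0$ in size less than $5$. Being an initial segment of the block, the head lies in $[1,h]$ and misses a terminal part of $S_0$ of size greater than $k+1$. By symmetry the tail lies in the final part of the block labeled by $h^{-1}$.

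Thus the middle of every block contains a $u$-segment of size greater than $k+1$, and Lemma~\ref{middle} completes the proof.
\end{proof}

\section{Proof of the main theorem}

We deduce Theorem~\ref{main} from the following more precise statement.

\begin{thm}\label{thm:main}
Let $n\ge2$, $k\ge1$ and $m\ge 9k+77$. Let $\mathcal T$ be Nielsen equivalent to the generating tuple $\mathcal T_m$ of $F\times F$. Then the following hold:
\begin{enumerate}
\item The tuple $\mathcal T$ does not have both an entry in $F\times1$ and an entry in $1\times F$.
\item If $(1,y)$ is an entry of $\mathcal T$, then every automorphic image of $y$ has length at least $k$.
\end{enumerate}
\end{thm}

\begin{proof}
The tuple $\mathcal T$ is the image under $(\alpha,\beta)$ of a basis of $\pi_1(\Delta,o)$. By Proposition~\ref{slide} there are a slide $\Delta'$ and a turn $\kappa$ of $\Gamma$ such that the cyclically reduced loops $p_1,\dots,p_{2n}$ in $\Delta'$ representing this basis do not take $\kappa$. Put $N=3k+25$, so that $m\ge3N+2$. By Lemma~\ref{dichotomy} there is a test pair $(\lambda,u)$ such that $\lambda(\tau')$ contains $u^{\pm N}$.

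By Lemma~\ref{survive}(1) we have $\lambda(p_i)\ne1$ for all $i$. So $\mathcal T$ has no entry in $1\times F$ if $\lambda=\alpha$, and no entry in $F\times1$ if $\lambda=\beta$. This proves (1).

Now let $(1,y)$ be an entry of $\mathcal T$ and let $p$ be the corresponding loop. Then $\alpha(p)=1$, so $\lambda=\beta$ and $u\in\{v,v'\}$. The loop $p$ crosses $\tau'$, because nontrivial reduced loops in $\Gamma$ have nontrivial $\alpha$-labels.

A loop in $\Delta'$ that crosses $\tau'$ exactly once maps to a loop in $\Delta$ that crosses $\tau$ exactly once. Since $\Delta$ is bipartite, the latter loop crosses an odd number of edges of $\Gamma$. As $w$ has even length, its $\alpha$-label has odd length and is therefore of infinite order. Hence $p$ is not a power of such a loop.

Lemma~\ref{survive}(2) now shows that $y$, which is conjugate to $\beta(p)$, cyclically contains $v^{\pm k}$ or $v'^{\pm k}$. Part (2) follows from Corollary~\ref{length}.
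\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The union of the two factors of $F\times F$ is the set of elements with non-abelian centralizer. So every automorphism permutes the factors, and $\Aut(F)\times\Aut(F)$ has index two in $\Aut(F\times F)$. In particular, Theorem~\ref{thm:main}(1) with $k=1$ already shows that $\mathcal T_m$ is not equivalent to $\mathcal S$ for $m\ge86$.

Consider the orbits of generating $2n$-tuples under Nielsen moves and the group $\Aut(F)\times\Aut(F)$. By Nielsen's theorem, applied to the first coordinates, each orbit contains a tuple with an entry of the form $(1,y)$. Assign to the orbit the least length of any such $y$. By Proposition~\ref{generates} and Theorem~\ref{thm:main}(2), this number is defined for the orbit of $\mathcal T_m$ and is at least $k$ once $m\ge9k+77$. So the tuples $\mathcal T_m$ lie in infinitely many orbits. Each equivalence class is a union of at most two orbits, and the theorem follows.
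\end{proof}

\begin{rem}
The tuples $\mathcal T_m$ all become Nielsen equivalent after a single trivial entry is added. Since $\mathcal T_m$ generates, Nielsen moves turn the new entry into $(w,1)$, and this entry can be used to change $\mathcal T_m$ into $\mathcal T_0$. The tuple $\mathcal T_0$ is visibly Nielsen equivalent to $\mathcal S$, and the extra entry can then be made trivial again.
\end{rem}

\end{document}
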